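\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\toro}{\mathbb{T}^1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\def\al{\alpha} \def\de{\delta} \def\te{\theta} \def\fhi{\varphi}
\def\ep{\varepsilon} \def\ga{\gamma} \def\la{\lambda} \def\om{\omega}
\theoremstyle{plain}
\newtheorem{MainThe}{Theorem}
\renewcommand{\theMainThe}{\Alph{MainThe}}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem*{Conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
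\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Physical measures for every parameter]{Physical measures for analytic skew-products and for every parameter of the forced quadratic family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a real-analytic partially hyperbolic skew-product over $\te\mapsto d\te$, subject to two explicit conditions on its unstable curves, has finitely many physical measures. Their supports are disjoint and their basins cover almost every point. Nothing is assumed about the central Lyapunov exponent, and the map is not perturbed. The main tool is an entropy argument which produces transverse unstable curves through almost every point. As a consequence, the map $(\te,x)\mapsto(d\te,\,a+\al\sin2\pi\te-x^2)$ has exactly one physical measure for every $d\ge2$ and all parameters with $\al\neq0$ for which an annulus $\{|x|\le\beta\}$ is trapping. This measure varies continuously, and it is absolutely continuous whenever area is expanded on average, in particular when the central exponent vanishes.
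\end{abstract}

\maketitle

\section{Introduction}

This paper is about the statistics of typical orbits for interval maps driven by an expanding circle map, when nothing is known about the Lyapunov exponent along the fibers.

The \emph{basin} $B(\mu)$ of an invariant probability $\mu$ is the set of points whose time averages converge to $\mu$, and $\mu$ is \emph{physical} if $B(\mu)$ has positive Lebesgue measure. A uniformly hyperbolic system has finitely many physical measures, whose basins cover almost every point. Palis \cite{Pa} conjectured that most systems behave in this way. For the quadratic maps $x\mapsto a-x^2$ this holds for almost every $a$, by a theorem of Lyubich \cite{Ly}. It does not hold for every $a$ (Hofbauer and Keller \cite{HK}), and the physical measure does not vary continuously with $a$ (Thunberg \cite{Th}).

In higher dimensions the problem has been approached in two ways. The first is to assume some hyperbolicity, in the spirit of the following statement.

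\begin{Conjecture}[Viana, \cite{Vi2}]
A smooth map whose Lyapunov exponents are non-zero Lebesgue almost everywhere has a physical measure.
\end{Conjecture}

Results in this direction were obtained by Keller \cite{Ke} for interval maps, by Bonatti and Viana \cite{BV} for negative central exponents, and by Alves, Bonatti and Viana \cite{ABV} under non-uniform expansion and slow recurrence to the critical set. Solano \cite{So} removed the recurrence hypothesis for partially hyperbolic skew-products of the annulus with non-positive Schwarzian derivative. For $C^\infty$ diffeomorphisms see Burguet \cite{Bu} and Ben Ovadia and Burguet \cite{BB}.

The second way is to perturb the map. Tsujii \cite{Ts} proved that a \emph{generic} partially hyperbolic surface endomorphism has finitely many physical measures whose basins cover almost every point. His theorem allows zero exponents, but it does not decide the question for a given map or a given family.

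The basic example is the family introduced by Viana \cite{Vi1},
\begin{equation}\label{viana}
\fhi_{a,\al}(\te,x)=(d\te,\ a+\al\sin2\pi\te-x^2).
\end{equation}
Its ergodic theory is well understood when $\al$ is small and the critical point of $a-x^2$ is strictly preperiodic, in which case both exponents are positive \cite{Vi1,Al,AV,BST,HS}. We treat the whole family. \emph{For every $d\ge2$ and all $(a,\al)$ with $\al\ne0$ for which an annulus $\toro\times[-\beta,\beta]$ is mapped into its interior, there is exactly one physical measure, and it depends continuously on $(a,\al)$.} Thus an arbitrarily weak forcing removes the pathologies of the quadratic family at all parameters. The central exponent passes through zero inside this family, so the result cannot follow from non-uniform hyperbolicity.

We deduce this from a theorem on analytic skew-products, in which the hypotheses on exponents of \cite{ABV,So} and the genericity of \cite{Ts} are replaced by two explicit conditions. Analyticity and the skew-product form are essential to our proofs, and we do not settle the conjectures of Palis or Viana in general.

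Our method is to measure how much information about the past of an orbit is contained in its position, in the $k$-jet of its unstable curve, and in the whole curve. By following the curve around the circle we show that it contains more information than the position. We then show that the slope alone already contains more. Hence transverse unstable curves pass through almost every point. This gives absolute continuity and $L^1$ compactness of densities, which we combine with a coupling argument when the exponent is zero.

Several ingredients come from earlier work. The use of transversality to handle neutral exponents is due to Tsujii \cite{Ts}, after Peres and Solomyak \cite{PS}. Alberti, Cs\"ornyei and Preiss \cite{ACP} showed that two transverse decompositions into curves force a planar measure to be absolutely continuous. Our entropy estimates are of the kind found in \cite{LY,Le,Ru}. For affine fiber maps, coincidences between analytic unstable curves were classified by Ren and Shen \cite{RS} and Gao and Shen \cite{GS}, and Ren \cite{Re} computed the dimension of the physical measure. Cantarino and Santiago \cite{CS} proved absolute continuity of fully supported Gibbs $u$-states with positive central exponent, for local diffeomorphisms whose unstable direction depends on the past. The coupling of curves follows \cite{Yo,Do}. For random perturbations with absolutely continuous noise, finiteness of physical measures was proved by Ara\'ujo \cite{Ar}.

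\subsection{Organization of the paper}
The results are stated in Section \ref{Statements}, and Section \ref{Prelim} collects basic facts about unstable curves. Section \ref{Entropy} proves the main technical result, Theorem \ref{C}. Section \ref{Compact} establishes compactness of densities. Theorem \ref{A} is proved in Section \ref{Physical}, and the family \eqref{viana} is treated in Section \ref{Quadratic}.

\section{Statement of the results}\label{Statements}

\subsection{Analytic skew-products}
Let $I$ be a compact interval, $M=\toro\times I$ with $\toro=\R/\Z$, and $d\ge2$ an integer. We consider maps
\[
\fhi:M\to M,\qquad \fhi(\te,x)=(d\te,f(\te,x)),
\]
where $f$ is real-analytic near $M$ and $f(M)$ lies in the interior of $I$. Write $\fhi^n=(d^n\te,f^n)$. We always assume that $\fhi$ is \emph{partially hyperbolic}: for some $C>0$ and $\sigma<1$,
\begin{equation}\label{PH}
|\partial_xf^n|\le C\sigma^nd^n\quad\text{on $M$, for all }n\ge1.
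\end{equation}
The \emph{central exponent} of an invariant probability $\mu$ is $\la(\mu)=\int\log|\partial_xf|\,d\mu$.

The pre-orbits of the base are indexed by the compact group $\Z_d=\varprojlim\Z/d^n\Z$. For $s\in\Z_d$, let $s^{(n)}\in\{0,\dots,d^n-1\}$ be the residue of $s$ modulo $d^n$. The corresponding pre-orbit of $\te\in\R$ is $\te_{-n}=(\te+s^{(n)})/d^n$.

\begin{Def}
A function $\ga:\R\to I$ is an \emph{unstable curve for $s$} if there are functions $\ga_n:\R\to I$, with a common Lipschitz constant, such that $\ga(\te)=f^n(\te_{-n},\ga_n(\te_{-n}))$ for all $\te$ and $n$. We denote by $S(\ga)$ the set of all such $s$. We often identify $\ga$ with its graph in $M$.
\end{Def}

These are the strong unstable manifolds of $\fhi$. Our hypotheses are that, for every unstable curve $\ga$,
\begin{enumerate}
\item[$(N_1)$] $S(\ga)$ has empty interior in $\Z_d$;
\item[$(N_2)$] $\ga$ is not contained in the critical set $\{\partial_xf=0\}$.
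\end{enumerate}

\begin{MainThe}\label{A}
If $\fhi$ satisfies $(N_1)$ and $(N_2)$, then it has finitely many physical measures $\mu_1,\dots,\mu_q$, and the following holds.
\begin{enumerate}[(i)]
\item They are ergodic, and their basins cover Lebesgue almost all of $M$.
\item Their supports are pairwise disjoint unions of unstable curves. Every non-empty compact forward invariant union of unstable curves contains one of these supports.
\item The exponent $\la(\mu_i)$ is finite. The measure $\mu_i$ is absolutely continuous if $\la(\mu_i)>-\log2$, and singular if $\la(\mu_i)<-\log d$. If all the sets $S(\ga)$ are countable, $\mu_i$ is absolutely continuous whenever $\la(\mu_i)>-\log d$.
\end{enumerate}
\end{MainThe}

\begin{Rem}
\noindent
\begin{enumerate}[(i)]
\item Some hypothesis is necessary. The product of $\te\mapsto d\te$, $d\ge5$, with a map from \cite{HK} is analytic and partially hyperbolic, and it has no physical measure.
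\item Condition $(N_2)$ plays the role of the no flat contact condition of \cite{Ts}. There is no assumption on the Schwarzian derivative or on the type of the critical points.
\end{enumerate}
\end{Rem}

Since $\log|\partial_xf|$ is upper semicontinuous, every $z\in B(\mu_i)$ satisfies
\begin{equation}\label{usc}
\limsup_{n\to\infty}\tfrac1n\log|\partial_xf^n(z)|\le\la(\mu_i).
\end{equation}
So in this class the criteria of Keller and Solano hold with a negative threshold.

\begin{Cor}
Assume $(N_1)$ and $(N_2)$. Lebesgue almost every point $z$ such that $\limsup\frac1n\log|\partial_xf^n(z)|>-\log2$ lies in the basin of an ergodic absolutely continuous invariant probability.
\end{Cor}

\subsection{The forced quadratic family}
The map \eqref{viana} sends $\toro\times[-\beta,\beta]$ into its interior exactly when
\begin{equation}\label{trap}
a+|\al|<\beta\qquad\text{and}\qquad a-|\al|>\beta^2-\beta .
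\end{equation}
Let $\mathcal P$ be the open set of $(a,\al)$ with $\al\neq0$ for which \eqref{trap} holds for some $\beta>0$.

\begin{MainThe}\label{B}
Let $d\ge2$. For every $(a,\al)\in\mathcal P$ and $\beta$ as in \eqref{trap}, the map $\fhi_{a,\al}$ has exactly one physical measure $\mu_{a,\al}$ in $\toro\times[-\beta,\beta]$. It is ergodic, and its basin has full Lebesgue measure in this annulus. The measure $\mu_{a,\al}$, in the weak topology, and its central exponent $\la_{a,\al}$ are continuous on $\mathcal P$. The measure is absolutely continuous if $\la_{a,\al}>-\log d$ and singular if $\la_{a,\al}<-\log d$.
\end{MainThe}

We leave open the case $\la_{a,\al}=-\log d$ of the last assertion.

\begin{Cor}\label{neutral}
For every $d\ge2$ there are parameters in $\mathcal P$ whose physical measure is absolutely continuous and has zero central exponent.
\end{Cor}

\subsection{Gibbs $u$-states}\label{ustates}
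For $\ga:\R\to I$ and $0\le i<d$ define
\[
T\ga(\te)=\ga(\te+1),\qquad G\ga(\te)=f\big(\te/d,\ga(\te/d)\big),\qquad G_i=T^iG.
\]
For a probability $P$ on curves, put $\cL P=\frac1d\sum_i(G_i)_*P$, and let $m(P)$ be the image of $\leb_{[0,1)}\times P$ under $(\te,\ga)\mapsto(\te,\ga(\te))$. Then $m(\cL P)=\fhi_*m(P)$. We call $P$ \emph{stationary} if it is carried by the unstable curves and $\cL P=P$. In this case $m(P)$ is an invariant probability, called a \emph{$u$-state}.

We say that $P$ is \emph{branching} if $m(P)$ is absolutely continuous and, for $m(P)$-almost every $z$, the conditional law of the slope $\ga'(\te)$ given $(\te,\ga(\te))=z$ is not a Dirac mass.

\begin{MainThe}\label{C}
Assume $(N_2)$. Let $P$ be an ergodic stationary measure, and let $\la$ be the central exponent of $m(P)$. Then $P$ is branching in each of these cases:
\begin{enumerate}[(i)]
\item $\la>-\log 2$, and $S(\ga)$ has empty interior for $P$-almost every $\ga$;
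\item $\la>-\log d$, and $S(\ga)$ is countable for $P$-almost every $\ga$.
\end{enumerate}
\end{MainThe}

\section{Preliminary results}\label{Prelim}
Condition $(N_2)$ is assumed until the end of Section \ref{Physical}.

\subsection{Admissible curves}
Note that $GT=T^dG$. For a word $w=w_0\dots w_{n-1}$, let $[w]=[kd^{-n},(k+1)d^{-n})$ be the cylinder of points whose first digits in base $d$ are $w$. Put $G_w=G_{w_{n-1}}\cdots G_{w_0}=T^kG^n$. The graph of $G_w\ga$ over $[0,1)$ is the image under $\fhi^n$ of the graph of $\ga$ over $[w]$. If $\ga$ and $\tilde\ga$ are $L$-Lipschitz and agree at a point of $[w]$, then \eqref{PH} gives
\begin{equation}\label{merge}
|G_w\ga(\te)-G_w\tilde\ga(\te)|\le 2CL\sigma^n(1+|\te|)\qquad(\te\in\R).
\end{equation}
Let $\Gamma_s$ be the set of unstable curves for $s$, and $\Gamma=\bigcup_s\Gamma_s$.

\begin{Le}\label{curves}
There is a set $\cA$ of functions $\R\to I$ which contains the constants, satisfies $T\cA=\cA$ and $G\cA\subset\cA$, and has the following properties.
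\begin{enumerate}[(a)]
\item Its elements extend to uniformly bounded holomorphic functions on a strip around $\R$, and $\cA$ is compact for locally uniform convergence.
\item $\Gamma_s=\bigcap_nT^{s^{(n)}}G^n\cA$, and every $\ga\in\Gamma_s$ is a limit of curves $T^{s^{(n)}}G^nx_n$ with $x_n$ constant.
\item There is $v_0>0$ such that $\ga+v\in\cA$ for all $\ga\in\Gamma$ and $|v|\le v_0$.
\end{enumerate}
\end{Le}
\begin{proof}
Choose $N$, a complex neighborhood $W$ of $\R\times I$ and $L>0$ such that $|\partial_xf^N|\le d^N/2$ and $|\partial_\te f^N|\le Ld^N/2$ on $W$. Let $\cA_0$ consist of the holomorphic functions on $\{|\operatorname{Im}\te|<r\}$ with $\ga(\R)\subset I$ and $|\ga'|\le L$. If $r$ is small, their graphs lie in $W$ and $G^N\cA_0\subset\cA_0$. Let $\cA$ be the union of the sets $G_w\cA_0$ with $0\le|w|<N$. It is invariant, and (a) holds on a thinner strip.

The intersection in (b) is decreasing, and it is contained in $\Gamma_s$ by definition. Conversely, by \eqref{merge}, every $\ga\in\Gamma_s$ is the limit of curves $T^{s^{(n)}}G^nx_n$. This proves (b). Taking $n$ to be a multiple of $N$ shows that $\Gamma\subset\cA_0$. Unstable curves take values in $f(M)$, so (c) follows.
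\end{proof}

The set $T^kG^n\cA$ depends only on $k$ modulo $d^n$. Hence $\{(\ga,s):\ga\in\Gamma_s\}$ is compact and $T\Gamma_s=\Gamma_{s+1}$. By compactness, $\Gamma_{i+ds}=G_i\Gamma_s$. All derivatives of the curves in $\cA$ are uniformly bounded on $\R$. By analyticity, $\dist(\ga,\tilde\ga)=\max_{[0,1]}|\ga-\tilde\ga|$ is a metric which defines the topology of $\cA$.

\begin{Le}\label{flat}
There are $n_0$ and a compact set $\cA_*\subset\cA$, invariant under the $G_i$, which contains a neighborhood of $\Gamma$ and all $G_w\cA$ with $|w|\ge n_0$, such that the functions $\log|\partial_xf(\cdot,\ga(\cdot))|$, $\ga\in\cA_*$, are uniformly integrable on $[0,1]$. In particular, their integral is continuous on $\cA_*$.
\end{Le}
\begin{proof}
The curves contained in the critical set form a compact set disjoint from $\Gamma$. Let $\mathcal O$ be an open neighborhood of this set whose closure misses $\Gamma$, and put $\cA_*=\{\ga:G_w\ga\notin\mathcal O\text{ for all }|w|\ge0\}$. The sets $\bigcup_{|w|=n}G_w\cA$ decrease to $\Gamma$, which gives the stated inclusions. The functions $F=\partial_xf(\cdot,\ga(\cdot))$, $\ga\in\cA_*$, form a compact family of non-zero holomorphic functions near $[0,1]$. So on $[0,1]$ we have $|F(\te)|\ge c\prod_j|\te-\te_j|$, with a uniform $c>0$ and a bounded number of factors.
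\end{proof}

The critical set is an analytic set of dimension at most one. Hence there is a finite set $\Theta\subset\toro$, containing the multiples of $1/d$, such that over each component of $\toro\setminus\Theta$ the critical set is a finite union of disjoint continuous graphs. These graphs and $\Theta\times I$ cut $M$ into a finite partition $\xi$. The map $\fhi$ is injective on each element of $\xi$, and $f(\te,\cdot)$ is monotone on each of its vertical slices, which are intervals. The boundary of $\xi$ is null for Lebesgue measure and for $m(P)$, whenever $P$ is carried by $\cA_*$. Also, $\fhi_*$ preserves absolute continuity, so an ergodic measure is either absolutely continuous or singular.

\subsection{Stationary measures and entropy}
Every probability $P$ on $\cA$ with $\cL P=P$ is carried by $\Gamma$. It is $T$-invariant, because $P=d^{-n}\sum_{k<d^n}(T^kG^n)_*P$ for all $n$. Its support is invariant under the $G_i$. We use standard facts on stationary measures (see \cite{Ki}): weak limits of the averages $\frac1{n_j}\sum_{k<n_j}\cL^kP_j$, $n_j\to\infty$, are stationary, stationary measures decompose into ergodic ones, and the latter give ergodic skew-products.

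A stationary $P$ defines a stationary process $(i_n,\ga_n)_{n\in\Z}$ with $\ga_{n+1}=G_{i_n}\ga_n$, where $\ga_n$ has law $P$. The digits $i_n,i_{n+1},\dots$ are independent and uniform, and they are independent of $(\ga_m,i_{m-1})_{m\le n}$. Put
\[
\te_n=\sum_{j\ge0}i_{n+j}d^{-j-1},\quad s_n=\sum_{j\ge0}i_{n-1-j}d^{j}\in\Z_d,\quad x_n=\ga_n(\te_n),\quad z_n=(\te_n,x_n).
\]
Then $(z_n)$ is an orbit of $\fhi$, and $\ga_n\in\Gamma_{s_n}$. By \eqref{merge}, $(z_m)_{m\le n}$ determines $\ga_n$. So the process is the natural extension of $\mu=m(P)$, and distinct stationary measures give distinct $u$-states. We write $\xi_n$ for the element of $\xi$ containing $z_n$, and $\xi^n=(\xi_{-1},\dots,\xi_{-n})$.

Suppose that a random point $z$ has density $u$, and that $\fhi^N(z)$ has density $u_N$. The conditional probability of $z$ given $\fhi^N(z)$ is $u(z)/\big(|\det D\fhi^N(z)|\,u_N(\fhi^Nz)\big)$. With $E(u)=\int u\log u\ge-\log\leb(M)$, this gives
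\begin{equation}\label{fold}
H\big(\xi(z),\dots,\xi(\fhi^{N-1}z)\,\big|\,\fhi^Nz\big)=\mathbb E\log|\det D\fhi^N(z)|+E(u_N)-E(u),
\end{equation}
provided that $E(u)$ and the expectation are finite. For an absolutely continuous $u$-state, the same expression and the fact that an integrable coboundary has mean zero give Rokhlin's formula
\begin{equation}\label{rokhlin}
H(\xi^N\mid z_0)=N\big(\log d+\la(\mu)\big).
\end{equation}
In particular, an ergodic $u$-state with $\la(\mu)<-\log d$ is singular.

\subsection{Crossing curves}
\begin{Le}\label{cross}
Let $J\subset[0,1]$ be an interval and $\tau>0$. Let $P_1,P_2$ be finite measures on $\cA$ such that $|\ga'-\tilde\ga'|\ge\tau$ on $J$ for $P_1\times P_2$-almost every $(\ga,\tilde\ga)$. Let $\nu_i$ be the restriction of $m(P_i)$ to $J\times I$. Then $\min(\nu_1,\nu_2)$ is absolutely continuous. If $\nu_1,\nu_2$ have densities $u_1,u_2$, then $\int u_1u_2\le\tau^{-1}P_1(\cA)P_2(\cA)$.
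\end{Le}
\begin{proof}
Let $u_i^h$ be the density of the average of the vertical translates of $\nu_i$ by amounts in $[-h,h]$. For a certain probability density $k_h$ on $\R$,
\[
\int u_1^hu_2^h=\iint\Big(\int_Jk_h\big(\ga(\te)-\tilde\ga(\te)\big)\,d\te\Big)dP_1\,dP_2\le\tau^{-1}P_1(\cA)P_2(\cA),
\]
by a change of variables. So the corresponding averages of $\min(\nu_1,\nu_2)$ are bounded in $L^2$, which proves the first assertion. The second follows from Fatou's lemma.
\end{proof}

\section{Entropy of the past}\label{Entropy}
In this section $P$ is an ergodic stationary measure, $\mu=m(P)$, $h$ is the entropy of $\mu$, $\la=\la(\mu)$ and $\la^-=\min(\la,0)$. By Lemma \ref{flat} and \eqref{PH}, $-\infty<\la<\log d$.

\subsection{Proof of Theorem \ref{C}}
Let $y^l_n=\ga_n^{(l)}(\te_n)$, so that $y^0_n=x_n$. Let $\cJ_k$ be the $\sigma$-algebra generated by $\te_0,y_0^0,\dots,y_0^k$. By analyticity, the $\cJ_k$ increase to the $\sigma$-algebra $\cJ_\infty$ generated by $(\te_0,\ga_0)$. Put
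\[
F_k=H(\xi_{-1}\mid\cJ_k),\qquad 0\le k\le\infty .
\]
These numbers decrease to $F_\infty$. Differentiating the relation between consecutive curves gives, for $l\ge1$,
\begin{equation}\label{jets}
d^l\,y^l_{n+1}=\partial_xf(z_n)\,y^l_n+Q_l(\te_n,y^0_n,\dots,y^{l-1}_n),
\end{equation}
with $Q_l$ smooth. Hence $\cJ_k$ and $\xi_{-1}$ together generate the $\sigma$-algebra of the $k$-jet at time $-1$. By the chain rule,
\begin{equation}\label{chain}
H(\xi^n\mid\cJ_k)=nF_k .
\end{equation}
We state three propositions, whose proofs occupy the rest of the section.

\begin{Pro}\label{ruelle}
$F_0\ge h+\la^-$. In particular, $h$ is finite.
\end{Pro}
\begin{Pro}\label{mono}
If $S(\ga)$ has empty interior for $P$-almost every $\ga$, then $F_\infty\le h-\log2$. If $S(\ga)$ is countable for $P$-almost every $\ga$, then $F_\infty\le h-\log d$.
\end{Pro}
\begin{Pro}\label{slope}
If $F_1=F_0$, then $F_\infty=F_0$.
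\end{Pro}

\begin{proof}[Proof of Theorem \ref{C} from the propositions]
In both cases the first two propositions give $F_\infty<F_0$. By the third, $F_1<F_0$. So the slope $y^1_0$ is not a function of $z_0$. Therefore there are disjoint compact intervals $A,B$ such that the parts of $\mu$ with slope in $A$ and with slope in $B$ are not mutually singular. Cut $[0,1]$ into intervals on which slopes vary by less than $\dist(A,B)/3$. Lemma \ref{cross} shows that $\mu$ is not singular, so it is absolutely continuous.

Let $D$ be the set of points at which the conditional law of the slope is not a Dirac mass. We know that $\mu(D)>0$. For almost every $z$, the conditional law at $\fhi(z)$ dominates a positive multiple of the image of the law at $z$ under the injective affine map given by \eqref{jets}. So $D$ is forward invariant up to a null set, and $\mu(D)=1$ by ergodicity.
\end{proof}

\subsection{Recovering the past from approximate data}
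Write $[y]_\de=\lfloor y/\de\rfloor$. We will use the following elementary bound. Suppose that $Y$ takes $N_0$ values, and at most $N_1$ values on the intersection of each atom of $\mathcal B$ with an event of probability $1-p$. Then
\begin{equation}\label{fano}
H(Y\mid\mathcal B)\le\log N_1+p\log N_0-p\log p-(1-p)\log(1-p).
\end{equation}

Let $D_j=|\partial_xf(z_{-j})|$. Given $\ep>0$, let $R_n$ be the event that $|\log(D_1\cdots D_j)-j\la|\le\ep n$ for all $0\le j\le n$. By Birkhoff's theorem its probability tends to $1$. We will compare a realization $\om\in R_n$ with another realization $\tilde\om$, and we write $\Delta^l_j=|y^l_{-j}-\tilde y^l_{-j}|$.

\begin{Le}\label{local}
Let $n$ be large and $j\le n$. Let $\om\in R_n$, and let $\tilde\om$ have the same $\te_0$ and $\xi^j$ as $\om$.
\begin{enumerate}[(a)]
\item If $\Delta^0_0\le\de\le e^{n(\la^--6\ep)}$, then $\Delta^0_j\le3\de e^{\ep n-j\la}\le3e^{-5\ep n}$.
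\item Let $\ep=1$. For each $k$ there is $C_k$ such that $\max_{l\le k}\Delta_0^l\le e^{-C_kn}$ implies $\max_{l\le k}\Delta^l_j\le e^{-n}$.
\end{enumerate}
\end{Le}
\begin{proof}
Let $C\ge1$ bound $|\partial_x^2f|$. Within distance $D_j/(C(n+1))$ of $x_{-j}$ we have $|\partial_xf|\ge D_jn/(n+1)$. Also, $f(\te_{-j},\cdot)$ is monotone between $x_{-j}$ and $\tilde x_{-j}$. Therefore
\begin{equation}\label{step}
\Delta^0_{j-1}<D_j^2/(4Cn)\quad\Longrightarrow\quad\Delta^0_j\le(1+1/n)\,\Delta^0_{j-1}/D_j .
\end{equation}
On $R_n$ we have $D_j^2\ge e^{2\la-4\ep n}$, which exceeds $12Cne^{-5\ep n}$ for large $n$. So induction gives $\Delta_j^0\le(1+1/n)^j\de/(D_1\cdots D_j)$, and (a) follows.

By \eqref{jets}, for $1\le l\le k$ and a constant $C'$ depending on $k$,
\begin{equation}\label{diff}
\big|d^l\Delta^l_{j-1}-D_j\Delta^l_j\big|\le C'\textstyle\sum_{m<l}\Delta^m_j .
\end{equation}
Together with \eqref{step}, this gives $\max_l\Delta^l_j\le(C''/D_j)^{k+1}\max_l\Delta^l_{j-1}$. On $R_n$ the product of these factors is at most exponential in $n$. This proves (b).
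\end{proof}

\begin{Le}\label{approx}
If $\de=\de_n\le e^{n(\la^--6\ep)}$, then $H(\xi^n\mid\te_0,[x_0]_\de)\le nF_0+o(n)$. If $\de=\de_n\le e^{-C_kn}$, then $H(\xi^n\mid\te_0,[y^0_0]_\de,\dots,[y^k_0]_\de)\le nF_k+o(n)$.
\end{Le}
\begin{proof}
Let $Y$ denote the conditioning data, with $k=0$ in the first case. Given $\eta>0$, choose a finite partition $\mathcal Q$ of the range of $(y^0,\dots,y^k)$ into boxes with null boundaries, such that $H(\xi_{-1}\mid\te_0,\mathcal Q_0)\le F_k+\eta$. Here $\mathcal Q_j$ is the box visited at time $j$. Since $(Y,\xi^j)$ determines $\te_{-j}$, the chain rule gives
\[
H(\xi^n\mid Y)\le\sum_{j<n}\Big(H(\xi_{-j-1}\mid\te_{-j},\mathcal Q_{-j})+H(\mathcal Q_{-j}\mid Y,\xi^j)\Big).
\]
By Lemma \ref{local}, $(Y,\xi^j)$ determines $\mathcal Q_{-j}$ on $R_n$, unless the jet at time $-j$ is exponentially close to the boundary of a box. So by \eqref{fano} the second terms tend to zero, uniformly in $j$.
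\end{proof}

\begin{proof}[Proof of Proposition \ref{ruelle}]
Since $\te_0$ is a function of $\xi_0,\xi_1,\dots$, taking $\de=e^{n(\la^--6\ep)}$ gives
\[
n\,h(\mu,\xi)\le H(\xi^n\mid\te_0)\le H([x_0]_\de)+H(\xi^n\mid\te_0,[x_0]_\de)\le n(F_0-\la^-+6\ep)+o(n).
\]
We may replace $\xi$ by any finite refinement. This does not change $F_0$, because $z_0$ and $\xi_{-1}$ determine $z_{-1}$, and it does not affect the two lemmas. Now take the supremum over refinements and let $\ep\to0$.
\end{proof}

\subsection{Following the curve around the circle}
For $\ga\in\Gamma$, let $\Pi(\ga)$ be the set of $t\in\Z_d$ for which there are integers $k_j$ with $T^{k_j}\ga\to\ga$ and $k_j\to t$ in $\Z_d$. It contains $0$ and is a closed subsemigroup of a compact group. So it is a closed subgroup.

\begin{proof}[Proof of Proposition \ref{mono}]
Let $\Omega_n$ be the closure of $\{(T^k\ga_n,s_n+k):k\in\Z\}$ in $\cA\times\Z_d$. This is a random compact set. From $GT=T^dG$ we get
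\[
\Omega_{n+1}=\{(G_i\ga,\,i+ds):(\ga,s)\in\Omega_n,\ 0\le i<d\}.
\]
So $\Omega_{n+1}$ is a function of $\Omega_n$, and $\Omega_n$ is independent of $i_n,i_{n+1},\dots$. It follows that the shift invariant $\sigma$-algebra $\cI$ generated by all the $\Omega_n$ is independent of the whole sequence of digits.

The pair $(\ga_0,\Omega_0)$ determines the set $\{s:(\ga_0,s)\in\Omega_0\}=s_0+\Pi(\ga_0)$, which is contained in $S(\ga_0)$. If $S(\ga_0)$ is countable, then $\Pi(\ga_0)$ is finite. It is then trivial, since $\Z_d$ has no torsion. If $S(\ga_0)$ has empty interior, then $\Pi(\ga_0)$ is not open. In that case it contains no element $t\equiv d^n\pmod{d^{n+1}}$, because such a $t$ is $d^n$ times a unit and generates a dense subgroup of $d^n\Z_d$. So the image of $\Pi(\ga_0)\cap d^n\Z_d$ in $d^n\Z_d/d^{n+1}\Z_d$ is a proper subgroup for each $n$, and $\Pi(\ga_0)$ has at most $(d/2)^n$ residues modulo $d^n$. Put $c=\log d$ in the countable case and $c=\log2$ in the other. With $i^n=(i_{-1},\dots,i_{-n})$, we have shown that
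\begin{equation}\label{coset}
H(i^n\mid\cJ_\infty\vee\cI)\le n(\log d-c).
\end{equation}

Let $F'=H(\xi_{-1}\mid\cJ_\infty\vee\cI)$. Given $\eta>0$, choose a finite $\cI$-measurable partition $\zeta$ with $H(\xi_{-1}\mid\cJ_\infty\vee\zeta)\le F'+\eta$. Let $\zeta^n$ be the join of its shifts to the times $0,-1,\dots,-n+1$. By \eqref{chain} and the chain rule,
\[
nF_\infty\le H(\zeta^n)+H(\xi^n\mid\cJ_\infty\vee\zeta^n)\le H(\zeta^n)+n(F'+\eta).
\]
Since $\cI$ is invariant, and $(\te_0,i^n)$ carries the same information as $\te_{-n}$,
\[
nF'=H(\xi^n\mid\cJ_\infty\vee\cI)\le H(i^n\mid\cJ_\infty\vee\cI)+H(\xi^n\mid\te_{-n},\zeta^n).
\]
Finally, because $\zeta^n$ is independent of $\te_{-n}$,
\begin{align*}
H(\zeta^n)+H(\xi^n\mid\te_{-n},\zeta^n)&=H(\zeta^n,\xi^n\mid\te_{-n})=H(\zeta^n,\xi^n\mid\te_0)-n\log d\\
&\le n(h-\log d)+o(n).
\end{align*}
Combining these three estimates with \eqref{coset} gives $F_\infty\le h-c+\eta$.
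\end{proof}

\subsection{From slopes to jets}
\begin{proof}[Proof of Proposition \ref{slope}]
Put $\de=(e^\la/d)^n$. For small $\ep$ we have $\de\le e^{n(\la^--6\ep)}$. Let $\om\in R_n$, and let $\tilde\om$ have the same $\te_0$, $[x_0]_\de$ and $\xi^n$. By \eqref{diff} with $l=1$ and Lemma \ref{local}(a),
\[
\Delta^1_0\le\frac{D_1\cdots D_n}{d^n}\Delta_n^1+C'\sum_{j=1}^n\frac{D_1\cdots D_{j-1}}{d^{j}}\Delta^0_j=O(\de e^{2\ep n}).
\]
Since $\ep$ is arbitrary, \eqref{fano} gives $H([y^1_0]_\de\mid\te_0,[x_0]_\de,\xi^n)=o(n)$. By Lemma \ref{approx} and \eqref{chain},
\begin{align*}
H([y_0^1]_\de\mid\te_0,[x_0]_\de)&=H(\xi^n\mid\te_0,[x_0]_\de)-H(\xi^n\mid\te_0,[x_0]_\de,[y_0^1]_\de)+o(n)\\
&\le nF_0-nF_1+o(n)=o(n).
\end{align*}

Say that a bounded quantity $Y(\te,\ga)$ is \emph{predictable at scale $r$}, where $r\ge\de$ depends on $n$, if
\[
\int_0^1H_P\big([Y(\te,\ga)]_r\,\big|\,[\ga(\te)]_\de\big)\,d\te=o(n).
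\]
Here $H_P$ is the entropy for $\ga$ distributed by $P$. This property is unaffected by errors of size $O(r)$, and it passes to larger scales. We claim that for every $k\ge1$,
\begin{equation}\label{pred}
\ga^{(l)}(\te)\text{ is predictable at scale }\de^{1-(l-1)/k}\text{ for }1\le l\le k.
\end{equation}
We have just proved the case $k=1$. Assume the case $k-1$, and let $t=\de^{1/k}$. For $1\le l\le k-1$ we have $(l-1)/(k-1)\le l/k$, so $t^l\ga^{(l)}(\te)$ is predictable at scale $\de$. Since $t^k=\de$, Taylor's formula shows that $\ga(\te+jt)$ is predictable at scale $\de$ for $0\le j<k$. Now apply the case $k=1$ at the points $\te+jt$. The values $\te>1-kt$ contribute only $O(nt)$ to the integral. We find that $\ga'(\te+jt)$ is predictable at scale $\de$. But
\[
\ga'(\te+jt)=\sum_{l=1}^{k}\frac{j^{l-1}}{(l-1)!}\,t^{l-1}\ga^{(l)}(\te)+O(\de),\qquad 0\le j<k,
\]
and the matrix of this linear system is invertible. So $t^{l-1}\ga^{(l)}(\te)$ is predictable at scale $\de$, which proves \eqref{pred}.

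In particular, $Y=([y_0^0]_t,\dots,[y_0^k]_t)$ satisfies $H(Y\mid\cJ_0)=o(n)$. Let $n'$ be the largest integer with $t\le e^{-C_kn'}$. It is comparable to $n$. By \eqref{chain} and Lemma \ref{approx},
\[
n'F_0=H(\xi^{n'}\mid\cJ_0)\le H(Y\mid\cJ_0)+H(\xi^{n'}\mid\te_0,Y)\le n'F_k+o(n).
\]
Hence $F_k=F_0$ for all $k$.
\end{proof}

\section{Compactness of densities}\label{Compact}
We now show that near a branching measure, the densities of iterated measures neither concentrate nor oscillate. The second half of the proof is a form of compensated compactness. Let $\rho_r$ be a smooth mollifier of radius $r$ on $\toro\times\R$.

\begin{Pro}\label{compact}
Let $P_j$ be probabilities on $\cA_*$, and let $n_j\to\infty$. Assume that $m(\cL^kP_j)$ has a density $u_{j,k}$ for all $k\geq0$, that $E(u_{j,0})=o(n_j)$, and that $\frac1{n_j}\sum_{k<n_j}\cL^kP_j$ converges to a branching measure $P$. Then
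\[
\lim_{r\to0}\ \limsup_{j\to\infty}\ \frac1{n_j}\sum_{k<n_j}\|u_{j,k}-\rho_r*u_{j,k}\|_1=0 .
\]
\end{Pro}

Put $\mu=m(P)$. For an interval $A$, let $u^A_{j,k}$ be the density of the part of $m(\cL^kP_j)$ with slope in $A$. Let $\cS$ be a finite partition of $\R$ into intervals, whose endpoints are not atoms of the law of the slope under $P$. Let $\cR$ be a dyadic grid on $M$. On each cell of $\cR$, let $q_A$ be the conditional probability under $P$ that the slope lies in $A$.

\begin{Le}\label{propor}
Given $\cS$ and $\eta>0$, every sufficiently fine grid $\cR$ satisfies
\[
\limsup_{j\to\infty}\frac1{n_j}\sum_{k<n_j}\sum_{A\in\cS}\|u^A_{j,k}-q_Au_{j,k}\|_1\le\eta .
\]
\end{Le}
\begin{proof}
Choose $k<n_j$ uniformly, and then $(\te,\ga)$ with law $\leb\times\cL^kP_j$. Let $z=(\te,\ga(\te))$, and let $\cS$ also denote the interval containing the slope. We write $H_j$ for entropies in this probability space, and $H$ for entropies in the stationary process of $P$.

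Fix $N$ and iterate $N$ more times. Let $z'$ and $\cS'$ be the final position and slope interval, and $\xi'$ the itinerary of these $N$ steps. Average \eqref{fold} over $k$. The terms $E(u_{j,k})$ telescope. They are bounded below, and by \eqref{fold} they are at most $E(u_{j,0})+O(k)$. So Lemma \ref{flat} and \eqref{rokhlin} give
\[
\liminf_jH_j(\xi'\mid z',k)\ge N\big(\log d+\la(\mu)\big)=H(\xi^N\mid z_0).
\]
On the other hand, conditioning only on the cell of $z'$ in a fine grid, and using that all the partitions have null boundaries, we get
\[
\limsup_jH_j(\xi'\mid z',k,\cS')\le H(\xi^N\mid z_0,\cS).
\]
The difference of the entropies on the left is at most $H_j(\cS'\mid z',k)=H_j(\cS\mid z,k)+o(1)$. The difference on the right equals $H(\cS\mid z_0)-H(\cS\mid z_0,\xi^N)$. The last term tends to zero as $N\to\infty$, since the past determines the slope. Thus $\liminf_jH_j(\cS\mid z,k)\ge H(\cS\mid z_0)$, and
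\[
\limsup_j\big(H_j(\cS\mid\cR)-H_j(\cS\mid z,k)\big)\le H(\cS\mid\cR)-H(\cS\mid z_0).
\]
The right side is small for fine $\cR$. The lemma follows from Pinsker's inequality, because the conditional probabilities given $\cR$ converge to the $q_A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
Fix a small $\ep>0$. In this proof $C$ denotes absolute constants. Since $P$ is branching, there is $\tau>0$ such that, outside a set of $\mu$-measure $\ep$, the conditional law of the slope has support of diameter greater than $3\tau$. Choose $\cS$ so that its intervals which meet the range of slopes have length at most $\ep\tau$. Call a cell of $\cR$ \emph{good} if there are $A,B\in\cS$ with $\dist(A,B)\ge\tau$ and $q_A,q_B\ge\kappa$. By martingale convergence, there is $\kappa>0$ such that the good cells of every fine grid have total $\mu$-measure at least $1-3\ep$. Fix such a grid, for which Lemma \ref{propor} holds with $\eta=\ep\kappa$.

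We omit the indices $j,k$. On each good cell $R$, choose $A,B$ as above and set $v=\min(u^A/q_A,\,u^B/q_B)$. Set $v=0$ on the other cells. For large $j$, the average over $k$ of $\|u-v\|_1$ is at most $C\ep$.

Pick $a\in A$ and $b\in B$. Tile the plane by parallelograms $Q$ which are squares of side $\ell$ in the coordinates $(x-a\te,\,x-b\te)$, so that $\leb(Q)=\ell^2/|a-b|$. Let $Q^+$ be the concentric square of side $(1+10\ep)\ell$, and keep only those $Q$ with $Q^+\subset R$. Let $A^+,B^+$ be neighborhoods of $A,B$ of radius at most $\ep\tau$, whose endpoints are not atoms. Take $\ell$ so small that a curve which passes through $Q$ with slope in $A$ has slope in $A^+$ over the whole projection of $Q^+$, and likewise for $B$.

Let $p_A$ be the $\cL^kP_j$-measure of the curves which pass through $Q$ with slope in $A$. Each of them stays in $Q^+$ over an interval of length at least $\ell/((1+2\ep)|a-b|)$. Hence
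\[
p_A\le(1+2\ep)\frac{|a-b|}{\ell}\int_{Q^+}u^{A^+},
\]
and the same holds for $B$. By Lemma \ref{cross}, $\int_Qu^Au^B\le p_Ap_B/((1-4\ep)|a-b|)$. It follows that
\begin{equation}\label{sharp}
\Big(\leb(Q)\int_Qv^2\Big)^{1/2}\le\frac{1+C\ep}2\int_{Q^+}\Big(\frac{u^{A^+}}{q_A}+\frac{u^{B^+}}{q_B}\Big).
\end{equation}

Let $S_2$ be the sum of the left sides of \eqref{sharp} over all the $Q$ in all good cells, averaged over $k$. Let $S_1\le S_2$ be the analogous quantity for $\int_Qv$. As $j\to\infty$, the averaged right sides converge to the corresponding integrals for $P$. As $\ell\to0$, the function $\sum_Q1_{Q^+}$ tends to $(1+10\ep)^2$ weakly$^*$ in $L^\infty(R)$, and $\mu$ is absolutely continuous. So we may fix $A^+,B^+$ close to $A,B$, and then $\ell$ small, in such a way that for large $j$
\[
1-C\ep\le S_1\le S_2\le1+C\ep .
\]
Let $v_Q$ be the mean of $v$ on $Q$. Then $\big(\int_Q|v-v_Q|\big)^2\le\leb(Q)\int_Qv^2-\big(\int_Qv\big)^2$. By the Cauchy--Schwarz inequality, the average over $k$ of $\sum_Q\int_Q|v-v_Q|$ is at most $(S_2^2-S_1^2)^{1/2}\le C\sqrt\ep$.

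So, on average over $k$, $u$ is within $C\sqrt\ep$ of $\sum_Qv_Q1_Q$ in $L^1$. These step functions lie in a fixed finite-dimensional space, on which convolution with $\rho_r$ tends to the identity. This proves the proposition.
\end{proof}

\section{Physical measures}\label{Physical}
Here we prove Theorem \ref{A}. Item (iii) will follow from Theorem \ref{C} and \eqref{rokhlin}, because the $\mu_i$ will be the ergodic $u$-states. For (i) and (ii) we use only $(N_2)$ and the following consequence of Theorem \ref{C}:
\begin{equation}\label{star}
\text{every ergodic stationary $P$ with $\la(m(P))\ge0$ is branching.}
\end{equation}

\subsection{Non-zero exponents}
The two lemmas below are versions of known arguments (see \cite{BV,ABV}). In both, $P$ is ergodic and $\mu=m(P)$.

\begin{Le}\label{negative}
Let $\la(\mu)<0$. Every open set of positive $\mu$-measure meets $B(\mu)$ in a set of positive Lebesgue measure. Moreover, there is an open set $\mathcal U\subset\cA$ with $P(\mathcal U)>0$, such that $\leb\{\te\in[0,1]:(\te,\ga(\te))\in B(\mu)\}\ge1/2$ for all $\ga\in\mathcal U$.
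\end{Le}
\begin{proof}
For small $\eta>0$ we have $\int\log(|\partial_xf|+\eta)\,d\mu<0$. By Birkhoff's theorem, $\mu$-almost every $z$ is the center of a vertical segment, of radius $r(z)>0$, whose iterates shrink to zero. This segment lies in $B(\mu)$. For a $P$-typical curve $\ga$ we have $r(\te,\ga(\te))>0$ for almost every $\te$. The first assertion follows from Fubini's theorem. For the second, choose $r>0$ such that $r(\te,\ga(\te))>r$ on half of $[0,1]$, and let $\mathcal U$ be the ball of radius $r$ around $\ga$.
\end{proof}

\begin{Le}\label{positive}
Let $\la(\mu)>0$. There is an open set $U$ with $\mu(U)>0$ and $\leb(U\setminus B(\mu))=0$.
\end{Le}
\begin{proof}
With $D_j=|\partial_xf(z_{-j})|$, the sum $\Sigma=\sum_{j\ge1}(D_j\cdot D_1\cdots D_j)^{-1}$ is finite almost surely. Let $V$ be the vertical segment of radius $r=c/\Sigma$ around $z_0$, where $c$ is a small constant depending only on $f$. We claim that $V$ pulls back along the orbit to segments $V_j\ni z_{-j}$, on which $|\partial_xf^j|$ is within a factor $2$ of $D_1\cdots D_j$. Indeed, on the segment of radius $4r/(D_1\cdots D_j)$ around $z_{-j}$, the function $\log|\partial_xf|$ varies by $O(r/(D_j\cdot D_1\cdots D_j))$. These variations add up to $O(c)$, and the claim follows by induction. In particular $|V_j|\to0$.

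By \eqref{star}, $\mu$ is absolutely continuous, so $\mu$-almost every point is a density point of $B(\mu)$ in its fiber. The convergence of the densities is uniform on a set of positive measure, which $(z_{-j})$ visits infinitely often. By bounded distortion, $B(\mu)$ has full length in $V$, almost surely.

Now fix a typical realization, and vary $\te_0$ while keeping the past digits and curves. The conclusion above holds for almost every $\te_0$, by independence. Changing $\te_0$ by $\eta$ changes $D_j$ by $O(\eta d^{-j})$, while $D_j\ge d^{-j/2}$ for large $j$. So $\Sigma$ stays bounded for small $\eta$. By Fubini's theorem, $B(\mu)$ has full measure in a neighborhood $U$ of $z_0$.
\end{proof}

\subsection{Finiteness and basins}
By \eqref{star} and Lemma \ref{negative}, every ergodic $u$-state is physical. So there are at most countably many of them, say $\mu_i=m(P^i)$, $i=1,2,\dots$.

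\begin{proof}[Proof of item (i) of Theorem \ref{A}]
Let $E_j$ be the complement of the union of the $B(\mu_i)$ with $i\le j$. It is forward invariant. It suffices to show that $\leb(E_j)=0$ for some $j$. Suppose not.

By the density theorem, there are a word $w$ with $|w|\ge n_0$ and an interval $J$ such that $E_j$ has density at least $1-1/j$ in $[w]\times J$. Let $P_j$ be the law of $G_wx$ for $x$ uniform in $J$. Then $m(\cL^kP_j)(E_j)\ge1-1/j$ for all $k$. These measures are absolutely continuous. The logarithm of a non-zero analytic function is integrable, so $E(u_{j,0})$ is finite by \eqref{fold}. Choose $n_j\to\infty$ with $E(u_{j,0})=o(n_j)$. Along a subsequence, $\bar P_j=\frac1{n_j}\sum_{k<n_j}\cL^kP_j$ converges to a stationary measure $P=\sum p_iP^i$. For each $i$,
\begin{equation}\label{miss}
m(\bar P_j)(B(\mu_i))\to0.
\end{equation}
If $p_i>0$ and $\la(\mu_i)<0$ for some $i$, this contradicts the second assertion of Lemma \ref{negative}. Otherwise $P$ is branching, by \eqref{star}. Proposition \ref{compact} and weak convergence then show that $m(\bar P_j)\to m(P)$ in total variation. So the left side of \eqref{miss} tends to $p_i$ for every $i$, which is again a contradiction.
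\end{proof}

\subsection{Zero exponent}
In this subsection, $\Lambda\subset\Gamma$ is a non-empty compact set invariant under the $G_i$. We assume that all the ergodic stationary measures carried by $\Lambda$ have zero exponent.

\begin{Pro}\label{zero}
Let $P,\tilde P$ be ergodic stationary measures with $\supp P\subset\Lambda\subset\supp\tilde P$. Then $P=\tilde P$.
\end{Pro}

We will couple the iterates of two nearby curves, using different digits for each, so that their distance tends to zero exponentially fast with positive probability.

\begin{Le}\label{slow}
Given $\ep>0$, there are $c,r_0>0$ with the following property. For large $n$ and every $\ga\in\Lambda$, there is a union of cylinders of length $n$, of measure at least $1-e^{-cn}$, whose points we call \emph{good}. If $\te$ is good and $0\le k\le l\le n$, then $\fhi^{l-k}$ is $e^{\ep n}$-Lipschitz on the vertical segment of radius $r_0e^{-\ep n}$ around $\fhi^k(\te,\ga(\te))$.
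\end{Le}
\begin{proof}
Choose $\eta>0$ so that $\chi=\log(|\partial_xf|+\eta)$ has integral less than $\ep/4$ for the finitely many ergodic $u$-states carried by $\Lambda$. By compactness, for large $N$ and all $\ga\in\Lambda$, the sum $\sum_{i<N}\chi(\fhi^i(\te,\ga(\te)))$ has mean at most $\ep N/3$. Since $\chi$ is Lipschitz, the oscillation of this sum on a cylinder of length $N$ is bounded independently of $N$. Fix $N$ so large that the maxima over these cylinders have mean at most $\ep N/2$.

Apply Azuma's inequality to consecutive blocks of $N$ digits. Outside a union of cylinders of measure $e^{-cn}$, we get $\sum_{k\le i<l}\chi(\fhi^i(\te,\ga(\te)))\le\ep n$ for all $k\le l\le n$. To conclude, choose $r_0$ so that $\partial_xf$ varies by at most $\eta$ over distance $r_0$.
\end{proof}

\begin{Le}\label{couple}
There are $K,c,t_0>0$ with the following property. Let $\ga\in\Lambda$, $\tilde\ga\in\Gamma$ and $\dist(\ga,\tilde\ga)\le t\le t_0$. Then there are $n\le K\log(1/t)$ and a pair of random words $w,\tilde w$ of length $n$, each uniformly distributed, such that $\dist(G_w\ga,G_{\tilde w}\tilde\ga)$ is at most $t^2$ with probability at least $9/10$, and at most $t^{1/8}$ with probability at least $1-t^c$.
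\end{Le}
\begin{proof}
Let $\te$ be uniform in $[0,1)$ and, independently, let $v$ be uniform in $[0,t^4]$. Put
\[
Z_k=\fhi^k(\te,\ga(\te)+v),\qquad\tilde Z_k=\fhi^k(\te,\tilde\ga(\te)+v).
\]
For $n\le K\log(1/t)$, apply Lemma \ref{slow} to $\ga$ with $\ep=1/(10K)$, so that $e^{\ep n}\le t^{-1/10}$. Let $t$ be small in terms of $K$, let $\te$ be good, and let $k\le n$. Then
\begin{equation}\label{track}
\begin{gathered}
|Z_k-\tilde Z_k|\le t^{1/2},\\
|Z_k-\fhi^k(\te,\ga(\te))|\le t^{3},\qquad|\tilde Z_k-\fhi^k(\te,\tilde\ga(\te))|\le t^{3}.
\end{gathered}
\end{equation}

We claim that there is $K_0$ such that, for small $t$, the densities of $Z_k$ and $\tilde Z_k$ are $1/100$-close in $L^1$ for some $k\le K_0\log(1/t)$. Otherwise there are counterexamples $(\ga_j,\tilde\ga_j,t_j)$ with $K_0=j$, where $t_j$ is as small as we wish. Put $n_j=\lfloor j\log(1/t_j)\rfloor$, and let $P_j$ and $\tilde P_j$ be the laws of $\ga_j+v$ and $\tilde\ga_j+v$. They are carried by $\cA_*$, and their initial densities satisfy $E=4\log(1/t_j)=o(n_j)$. We may assume that the probability of not being good tends to zero. By \eqref{track}, along a subsequence the averages of their first $n_j$ iterates converge to a stationary measure carried by $\Lambda$. This measure is branching by \eqref{star}, so Proposition \ref{compact} applies to both sequences. For fixed $r$, \eqref{track} also gives $\|\rho_r*(u_{j,k}-\tilde u_{j,k})\|_1\to0$, uniformly in $k\le n_j$. Hence $\|u_{j,k}-\tilde u_{j,k}\|_1$ tends to zero on average over $k$. This contradiction proves the claim.

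Fix $k$ as in the claim. Let $n'=\lceil4\log(1/t)/\log d\rceil$, $n=k+n'$ and $K=K_0+7$. By \eqref{track}, we can divide $I$ into intervals of length $t^{1/4}$ so that $Z_k$ and $\tilde Z_k$ fall in the same vertical interval, except with probability $t^{1/4}+e^{-cn}$. So the laws of the pair (fiber, interval) for $Z_k$ and $\tilde Z_k$ agree up to this mass.

Now couple the laws of $Z_k$ and $\tilde Z_k$ in a new way. First match their common part. The two remainders have the same difference as the original laws. So they can be matched within the same fiber and interval, up to mass $t^{1/4}+e^{-cn}$. Lifting this coupling, we obtain $(\te,v)$ and $(\tilde\te,\tilde v)$, each with the original law, such that
\[
Z=\fhi^k(\te,\ga(\te)+v)\quad\text{and}\quad\tilde Z=\fhi^k(\tilde\te,\tilde\ga(\tilde\te)+\tilde v)
\]
coincide with probability at least $0.99$, and lie in the same fiber within distance $t^{1/4}$ except with probability $t^{1/4}+e^{-cn}$.

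Let $w,\tilde w$ be the first $n$ digits of $\te,\tilde\te$. Suppose that $\te$ and $\tilde\te$ are good, and that $Z,\tilde Z$ lie in the same fiber within distance $t^{1/4}$. Then the last $n'$ digits of $w$ and $\tilde w$ agree. Over the cylinder of these digits, which has length at most $t^4$, the two curves at time $k$ differ by at most $|Z-\tilde Z|+3t^3$, by \eqref{track}. All the points of $[w]$ are good, so
\[
\dist(G_w\ga,G_{\tilde w}\tilde\ga)\le t^{-1/10}\big(|Z-\tilde Z|+3t^3\big).
\]
Since $n\ge n'$, the probability $e^{-cn}$ is at most a positive power of $t$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
Put $t_\ell=\exp(-2^\ell)$, $\mu=m(P)$ and $\tilde\mu=m(\tilde P)$. For any $\ell_0$ there are $\ga\in\Lambda$ and $\tilde\ga\in\Gamma$ with $\dist(\ga,\tilde\ga)\le t_{\ell_0}$, such that almost every point of $\ga$ lies in $B(\mu)$ and almost every point of $\tilde\ga$ lies in $B(\tilde\mu)$.

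Start at level $\ell_0$ and apply Lemma \ref{couple} repeatedly. At level $\ell$ we use $t=t_\ell$. We move to level $\ell+1$ if the new distance is at most $t^2$, and otherwise to level $\ell-3$ if it is at most $t^{1/8}$. We stop in the remaining case, or when $t_\ell>t_0$, and from then on we use independent digits. Given the history at the end of any step, the future digits of each curve are independent and uniform.

At each step, the conditional expectation of $2^{-\ell/2}$, taken to be $0$ after stopping, is multiplied by at most $0.9\cdot2^{-1/2}+0.1\cdot2^{3/2}<0.92$. So the expected number of visits to level $\ell$ is at most $13\min(1,2^{(\ell-\ell_0)/2})$, and the level tends to infinity unless we stop. Since $\sum t_\ell^c<\infty$, the probability of ever stopping is less than $1/4$ when $\ell_0$ is large. Let $N_\ell$ be the number of digits used before first reaching level $\ell>\ell_0$. On the event of never stopping, its integral is at most $\sum_{i<\ell}13K2^i\le13K2^\ell$. By Markov's inequality, the event $W_\ell$ that level $\ell$ is reached with $N_\ell\le52K2^\ell$ has probability at least $1/2$.

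Let $\psi$ be a Lipschitz function on $M$, and let $n=\lfloor\eta2^\ell\rfloor$. If $\eta>0$ is small enough in terms of $\sup|\partial_xf|$, then
\[
\Psi(\ga)=\frac1n\sum_{i<n}\int_0^1\psi\big(\fhi^i(\te,\ga(\te))\big)\,d\te
\]
differs by $o(1)$, as $\ell\to\infty$, on curves at distance at most $t_\ell$. The value of $\Psi$ on the first curve at time $N_\ell$ is the conditional expectation of the average of $\psi$ along the first orbit over the times $[N_\ell,N_\ell+n)$. That orbit lies in $B(\mu)$ almost surely, and $N_\ell=O(n)$ on $W_\ell$. So by dominated convergence, the mean of this value conditioned on $W_\ell$ tends to $\int\psi\,d\mu$. For the second curve it tends to $\int\psi\,d\tilde\mu$. Hence $\mu=\tilde\mu$.
\end{proof}

\subsection{Supports}
\begin{proof}[End of proof of Theorem \ref{A}]
Let $\Lambda\subset\Gamma$ be minimal among the non-empty compact sets invariant under the $G_i$. It carries ergodic stationary measures, and each of them has support $\Lambda$. Choose one of them, $P$, with non-zero exponent if possible. Let $\tilde P$ be any ergodic stationary measure whose support contains $\Lambda$. We claim that $\tilde P=P$.

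If the exponent of $P$ is zero, this is Proposition \ref{zero}. If it is negative, then $\tilde P(\mathcal U)>0$ in Lemma \ref{negative}, so $m(\tilde P)$ charges the basin of $m(P)$. If it is positive, then $m(\tilde P)$ charges the set $U$ of Lemma \ref{positive}. By \eqref{star} or Lemma \ref{negative}, the basin of $m(\tilde P)$ meets $U$ in positive Lebesgue measure, so the two basins intersect. This proves the claim.

Every compact invariant set contains a minimal one. So the supports of $P^1,\dots,P^q$ are exactly the minimal sets, and they are disjoint. The support of $\mu_i$ is the union of the curves in $\supp P^i$. If curves of $\supp P^i$ and $\supp P^j$ meet at a point, then \eqref{merge} shows that these compact sets intersect, so $i=j$. Finally, the unstable curves contained in a compact forward invariant subset of $M$ form a compact set invariant under the $G_i$. This proves (ii).
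\end{proof}

\section{The quadratic family}\label{Quadratic}
Let $\fhi=\fhi_{a,\al}$ and $I=[-\beta,\beta]$, with $\al\ne0$ and \eqref{trap}. Write $p(\te)=a+\al\sin2\pi\te$, $e(\te)=e^{2\pi\mathrm i\te}$ and $\al'=\al/(2\mathrm i)$. From \eqref{trap},
\begin{equation}\label{disc}
|\al'|+(\beta/2)^2<\beta/2,\qquad\text{and so}\qquad|\al'|<1/4 .
\end{equation}

\subsection{Verification of the hypotheses}
Partial hyperbolicity holds for all $d\ge2$ (compare \cite{BST}). Indeed, $f$ takes values in some $[-\beta',\beta']$ with $\beta'<\beta$. For $y=p-x^2$,
\[
4x^2(\beta^2-x^2)=4(p-y)(y-p+\beta^2)\le4(\beta'^2-y^2)\le(2\beta'/\beta)^2(\beta^2-y^2).
\]
So the fiber maps expand the metric $dx/\sqrt{\beta^2-x^2}$ by at most $2\beta'/\beta<2$, and \eqref{PH} follows.

\begin{Le}\label{top}
Unstable curves are entire functions which satisfy
\begin{equation}\label{cosh}
|\ga(\te)|\le\beta\cosh(2\pi\operatorname{Im}\te/d).
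\end{equation}
There is $c_*\ne0$ such that $\ga(\te)\,e(-(\te+s^{(1)})/d)\to c_*$ as $\operatorname{Im}\te\to-\infty$, for every $\ga\in\Gamma_s$. For $d\ge3$ we have $c_*=\al'$. For $d=2$ we have $c_*=\al'-c_*^2$ and $|c_*|<1/4$.
\end{Le}
\begin{proof}
By induction, $T^kG^nx$ is a real trigonometric polynomial with frequencies in $[-1/d,1/d]$, bounded by $\beta$. So it satisfies \eqref{cosh}, by the Duffin--Schaeffer inequality (see \cite[Chapter 6]{Bo}). This passes to the limit in Lemma \ref{curves}(b).

Let $w(\te)$ be the normalized function in the statement. Write $\ga=G_i\ga_1$, where $s=i+ds'$ and $\ga_1\in\Gamma_{s'}$, and let $w_1$ be the normalized function of $\ga_1$. With $u=(\te+i)/d$,
\[
w(\te)=e(-u)\,p(u)-e\big(-u+2(u+s'^{(1)})/d\big)\,w_1(u)^2 .
\]
The first term tends to $\al'$. For $d\ge3$ the second tends to $0$. For $d=2$ its exponential factor equals $1$. In this case let $W$ be the set of all limit values of $w(\te)$ as $\operatorname{Im}\te\to-\infty$, with $\ga$ and $s$ allowed to vary. By \eqref{cosh}, $W$ lies in the disc $|c|\le\beta/2$, and $W$ is contained in its image under $c\mapsto\al'-c^2$. By \eqref{disc}, this map sends the disc into its interior. So $W$ consists of the attracting fixed point $c_*$.

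Finally, $2c_*+1$ has positive real part, and its square $1+4\al'$ has real part $1$. Hence $\operatorname{Re}c_*\ge0$, and $0<|c_*|=|\al'|/|1+c_*|<1/4$.
\end{proof}

In particular no unstable curve is constant, so $(N_2)$ holds. Moreover, $\ga\in\Gamma_s$ determines $s^{(1)}$. Put $\ga_*(\te)=2\operatorname{Re}(c_*e(\te/d))$.

\begin{Le}\label{single}
For every unstable curve, $S(\ga)$ is a single point, unless $d=2$, $a=2|c_*|^2$ and $\ga=\pm\ga_*$. In this exceptional case, $\{\pm\ga_*\}$ is invariant under the $G_i$.
\end{Le}
\begin{proof}
Suppose that $s\ne\tilde s$ both lie in $S(\ga)$. Choose successive preimages $\ga_n$ and $\tilde\ga_n$ of $\ga$ in $\Gamma$, along $s$ and $\tilde s$. A curve determines the first digit of its past. So there is a first $n$ with $\ga_n\ne\tilde\ga_n$, and these two curves have the same image under the same $G_i$. Thus $\tilde\ga_n=-\ga_n$. By Lemma \ref{top}, the first digits $j,\tilde\jmath$ of their pasts differ by $d/2$. The sine terms then cancel in $\ga_n+\tilde\ga_n=0$, which becomes
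\[
u^2+v^2=2a,\qquad u(\te)=\ga_{n+1}\Big(\frac{\te+j}d\Big),\quad v(\te)=\tilde\ga_{n+1}\Big(\frac{\te+\tilde\jmath}d\Big).
\]
So $a>0$, and $u+\mathrm iv$ is an entire function of exponential type with no zeros and with constant modulus on $\R$. Hence $u$ is a sinusoid of amplitude $\sqrt{2a}$. By Lemma \ref{top}, $\ga_{n+1}=T^k\ga_*$, where $k$ is the first digit of its past, and $a=2|c_*|^2$.

If $d\ge3$, this says that $\ga_{n+1}(\te)=p((\te+k)/d)-a$. Then $\ga_{n+2}$ is constant, which is impossible. If $d=2$, the relations $a=2|c_*|^2$ and $c_*=\al'-c_*^2$ give $G(\pm\ga_*)=\ga_*$, while $T\ga_*=-\ga_*$. Hence $\ga=\pm\ga_*$.
\end{proof}

Outside the exceptional case, Theorem \ref{A} applies with all the sets $S(\ga)$ countable. In the exceptional case, an ergodic stationary measure either gives no mass to $\{\pm\ga_*\}$, or has exponent $\int_0^1\log|2\ga_*|=\log|2c_*|<-\log2$. So in all cases, Theorem \ref{C}(ii) applies to every ergodic stationary measure with exponent greater than $-\log d$. Thus \eqref{star} holds, and so do all the conclusions of Theorem \ref{A}, with threshold $-\log d$ in (iii).

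\subsection{Uniqueness}
We use the fiber over the fixed point $\te=0$, where $\fhi$ acts as $Q(x)=a-x^2$. Two classical facts about $Q$ are needed (see \cite[Chapter II]{MS}). First, since $Q$ has no wandering intervals, a non-degenerate subinterval of $I$ on which all iterates are monotone contains points attracted to a non-repelling cycle. Second, by Singer's theorem, such a cycle has a point $y$ for which the whole closed segment between $0$ and $y$ is attracted to the cycle.

For $\ga\in\Gamma$, let $J(\ga)$ be the closed convex hull of $\ga(\Z)$.

\begin{Le}\label{hull}
$J(\ga)$ is not a single point.
\end{Le}
\begin{proof}
Otherwise $(\ga(\te)-\ga(0))/\sin\pi\te$ is entire, and it is bounded by \eqref{cosh}. So it is a real constant. By Lemma \ref{top}, this forces $d=2$ and $c_*$ purely imaginary. Taking real parts in $c_*=\al'-c_*^2$ gives $c_*=0$, a contradiction.
\end{proof}

\begin{Pro}\label{unique}
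There is only one stationary measure.
\end{Pro}
\begin{proof}
Suppose that there are two ergodic ones, with supports $\Lambda_1,\Lambda_2$. By Theorem \ref{A}(ii), there is $\de>0$ such that $|\ga_1-\ga_2|\ge\de$ on $\R$ whenever $\ga_i\in\Lambda_i$. The compact sets $X_i=\{\ga(0):\ga\in\Lambda_i\}$ are disjoint and $Q$-invariant. Since $Q$ is even, the numbers $r_i=\min_{X_i}|x|$ are different. Say $r_1<r_2$.

Let $\ga\in\Lambda_2$. The endpoints of $J(\ga)$ lie in $X_2$. We claim that $J(\ga)$ misses $X_1$. Otherwise $\ga(k)<\ga_1(0)<\ga(k')$ for some integers $k,k'$ and some $\ga_1\in\Lambda_1$. The curves $T^k\ga$ and $T^{k'}\ga$ cannot cross $\ga_1$. So $\ga(\te+k')\ge\ga(\te+k)+2\de$ for all $\te$, which is impossible because $\ga$ is bounded.

It follows that $J(\ga)\subset\{|x|\ge r_2\}$ and $\dist(J(\ga),X_1)\ge\de$, for every $\ga\in\Lambda_2$. Since $G\ga(dk)=Q(\ga(k))$, the map $Q$ sends $J(\ga)$ monotonically into $J(G\ga)$. By Lemma \ref{hull} and the first fact above, $Q$ has a non-repelling cycle which lies in $\{|x|\ge r_2\}$ and misses $X_1$. By the second fact, this cycle attracts $r_1$ or $-r_1$. But $Q(\pm r_1)$ belongs to the compact invariant set $X_1$, a contradiction.
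\end{proof}

\subsection{Continuity}
\begin{proof}[End of proof of Theorem \ref{B}]
Only continuity remains to be proved. Let $(a_j,\al_j)\to(a,\al)$ in $\mathcal P$. The same $\beta$ works for large $j$. The unstable curves of all these maps lie in the compact set of real entire functions satisfying \eqref{cosh}, and the $G_i$ depend continuously on the curve and on the parameters. By a diagonal argument, every limit of unstable curves of $\fhi_{a_j,\al_j}$ is an unstable curve of $\fhi_{a,\al}$. So every limit of the stationary measures is stationary, and they converge by Proposition \ref{unique}.

All these curves together form a compact family of non-zero entire functions. As in Lemma \ref{flat}, $\int_0^1\log|2\ga|$ is continuous on this family. Hence the exponents also converge.
\end{proof}

\begin{proof}[Proof of Corollary \ref{neutral}]
The set $\mathcal P\cap\{\al>0\}$ is convex. If one can take $\beta<1/2$, then $\la_{a,\al}<0$. Now let $a\in(1,2)$ be such that the critical point of $a-x^2$ is strictly preperiodic, and let $\al>0$ be small. Then $(a,\al)\in\mathcal P$, and almost every point has positive fiber exponent, by \cite{Vi1} for $d\ge16$ and by \cite{BST,HS} in general. So $\la_{a,\al}>0$ by \eqref{usc}. By continuity, the exponent vanishes somewhere on the segment joining two such parameters.
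\end{proof}

\end{document}
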